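\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dt}{\Delta t}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\TV}{TV}

\title[Landau's law of decay outside a ball]{Landau's law of decay for spherically symmetric gas flow outside a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study spherically symmetric solutions of the barotropic Euler equations outside a ball in three space dimensions. For every compactly supported perturbation of the state of rest with small total variation, we construct a global entropy solution whose variation stays small for all time. We prove that it approaches an $N$-wave of width $\sqrt{\log t}$ and amplitude $1/(r\sqrt{\log t})$, as predicted by Landau. The $N$-wave is nontrivial whenever the excess mass is positive, and the energy then decays exactly like $(\log t)^{-1/2}$.
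\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with spherically symmetric motions of a barotropic gas in the exterior of the unit ball of $\R^3$:
\begin{align}
&\begin{cases}
\pa_t(r^2\rho)+\pa_r(r^2\rho u)=0,\\
\pa_t(r^2\rho u)+\pa_r(r^2\rho u^2)+r^2\pa_r p(\rho)=0,
\end{cases}
\qquad t>0,\ r>1,\label{Euler}\\
&\ u(t,1)=0,\qquad (\rho,u)(0,r)=(\rho_0,u_0)(r).\label{Data}
\end{align}
Here $\rho$ is the density and $u$ is the radial velocity. The data are small perturbations of the state of rest $(1,0)$. The pressure $p$ is smooth near $\rho=1$, with $p'(1)=1$ and $p''\ge0$, and we put
$$
\kappa=1+\tfrac12p''(1).
$$
The main example is $p=\rho^\gamma/\gamma$ with $\gamma\ge1$, for which $\kappa=(\gamma+1)/2$.

The Euler equations violate the null condition, and arbitrarily small smooth disturbances can develop singularities (Sideris~\cite{Sid}). In spherical symmetry, the resulting shock has been constructed for a short time by Yin~\cite{Yin} and by Christodoulou--Lisibach~\cite{CL}. See Abbrescia--Speck--Yu~\cite{ASY} for recent global results on classical solutions.

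The behavior long after shocks have formed was predicted by Landau~\cite{Lan} in 1945 (see also Whitham~\cite{Whi}). According to his formal argument, the disturbance turns into an $N$-wave. Its two fronts lie at a distance of order $\sqrt{\log t}$ from the sound cone $r=t$, and its amplitude is of order $1/(r\sqrt{\log r})$.

For plane waves the corresponding theory is classical. Glimm~\cite{Gli} constructed global solutions of small variation, and their decay and convergence to $N$-waves were established by Glimm--Lax~\cite{GL}, DiPerna~\cite{DiP} and Liu~\cite{Liu77}. Liu~\cite{Liu79} extended Glimm's method to geometric source terms with small integrable coefficients.

The coefficient $2/r$ which arises in \eqref{Euler} is not integrable. Global weak solutions outside a ball were obtained for the isothermal gas by Makino--Mizohata--Ukai~\cite{MMU}. Compensated compactness gives spherically symmetric solutions for other pressure laws (see Tsuge~\cite{Tsu} and Chen--Wang~\cite{CW}), but it does not control their variation. None of these results gives an asymptotic profile. Yang~\cite{Yan} took up the problem of bounding the variation uniformly in time for small perturbations of the state of rest outside a ball. He observed that one has to exploit cancellations among infinitely many reflected waves, and obtained such bounds for a model in which all waves travel at constant speeds.

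The closest result on Landau's law is due to Ginsberg--Rodnianski~\cite{GR}. They proved global existence and decay, without any symmetry, for data which already contain two shocks and are close to an $N$-wave. Their shocks obey the jump conditions of irrotational flow. To our knowledge, the emergence of the $N$-wave from general data has remained open even for \eqref{Euler}--\eqref{Data}, and so has the uniform bound on the variation.

We settle both questions for \eqref{Euler}--\eqref{Data}. The strategy comes from Katayama--Murotani--Sunagawa~\cite{KMS}, who studied dissipative cubic wave equations in two space dimensions. They first prove an estimate with a weight in $t-r$. They then treat the outgoing part of the solution as a solution of a dissipative profile equation in the time $\log t$, with an integrable error. The decay of the energy results from combining the decay of the profile with the weight.

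In our problem there is no damping term. The dissipation takes place in the shocks, and the profile equation is the Burgers equation. Since the solution is discontinuous, we obtain the weight in $t-r$ from a weighted Glimm functional in place of the vector field method.

\section{The main result and its applications}
\subsection{Global existence and the asymptotic profile}
Define $e(\rho)$ by $e''=p'/\rho$ and $e(1)=e'(1)=0$, and set
$$
\eta=\tfrac12\rho u^2+e(\rho),\qquad q=\rho u\left(\tfrac12u^2+e'(\rho)\right).
$$
By an \emph{entropy solution} we mean a bounded pair $(\rho,u)$ with $\inf\rho>0$ which has locally bounded variation on $[0,\infty)\times[1,\infty)$, is continuous in $t$ with values in $L^1_{\rm loc}$, satisfies \eqref{Data} in the sense of traces, and satisfies \eqref{Euler} and
\begin{equation}\label{EnIneq}
\pa_t(r^2\eta)+\pa_r(r^2q)\le0
\end{equation}
in the sense of distributions. We write $\TV$ for the total variation on $1<r<\infty$, and take functions of bounded variation to be right continuous.

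For $M\ge0$ and $\tau>0$ we define the $N$-wave
$$
N_M(\tau,\sigma)=
\begin{cases}
\sigma/(\kappa\tau), & |\sigma|<\sqrt{2\kappa M\tau},\\
0, & |\sigma|\ge\sqrt{2\kappa M\tau}.
\end{cases}
$$

\begin{thm}\label{Main}
Let $R>1$. There are positive constants $\eps_0$ and $C$, depending only on $p$ and $R$, with the following property. Suppose that $(\rho_0,u_0)=(1,0)$ for $r\ge R$ and
$$
\eps:=\TV(\rho_0)+\TV(u_0)\le\eps_0.
$$
Then \eqref{Euler}--\eqref{Data} has a global entropy solution, which equals $(1,0)$ for $r\ge t+R+\log(1+t)$ and satisfies
\begin{align}
\TV\bigl(r(\rho(t)-1)\bigr)+\TV\bigl(ru(t)\bigr)&\le C\eps,\label{MainTV}\\
r\bigl(|\rho(t,r)-1|+|u(t,r)|\bigr)&\le C\eps\bigl(1+(t-r-\log r)_+\bigr)^{-3/4}\label{MainTail}
\end{align}
for all $t\ge0$.

Moreover, there is a number $M\ge0$ such that the following holds for $t\ge2$ and $\tau=\log t$, where $v$ stands for either $\rho-1$ or $u$:
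\begin{equation}\label{MainSup}
\Bigl|\sup_{r>1}r|v(t,r)|-\sqrt{2M/(\kappa\tau)}\Bigr|\le C\tau^{-7/12},
\end{equation}
and
\begin{equation}\label{MainN}
|rv(t,r)-N_M(\tau,r-t)|\le C\tau^{-7/12}
\quad\text{if }\ \bigl||r-t|-\sqrt{2\kappa M\tau}\bigr|\ge\tau^{5/12}.
\end{equation}
\end{thm}

\begin{rmk}
(1) Nothing is assumed about the shape of the data. They may be smooth, or they may have infinitely many jumps.\\
(2) When $M>0$, the error in \eqref{MainN} is small compared with the amplitude $\tau^{-1/2}$. The two excluded intervals contain the fronts, and they are short compared with the width $\tau^{1/2}$. We do not claim that each front is a single jump, or that the exponents $3/4$, $7/12$ and $5/12$ are optimal.\\
(3) The solution is a limit of a Glimm scheme, and we do not discuss uniqueness. The ball is essential to the proof, because it prevents incoming waves from focusing. Flows which fill the whole space are not covered.
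\end{rmk}

Sections~\ref{Prelim}, \ref{Reduction} and \ref{KeySec} contain the tools, and the proof of Theorem~\ref{Main} occupies Section~\ref{ProofSec}. The two corollaries below are proved in Section~\ref{CorSec}.

\subsection{The decay of the energy}
The energy
$$
E(t)=\int_1^\infty\eta(t,r)\,r^2dr
$$
is conserved as long as the solution is smooth. Nevertheless all of it is eventually dissipated.

\begin{cor}\label{Energy}
The solution in Theorem~\ref{Main} satisfies
$$
E(t)=\frac{2(2M)^{3/2}}{3\sqrt{\kappa\log t}}+O\bigl((\log t)^{-7/12}\bigr),\qquad t\to\infty.
$$
\end{cor}

\subsection{Nontriviality of the profile}
The rates in \eqref{MainSup} and Corollary~\ref{Energy} are exact when $M>0$. This can often be read off from the data.

\begin{cor}\label{Positive}
In Theorem~\ref{Main} we have $M>0$ if
\begin{equation}\label{PosMass}
\int_1^\infty(\rho_0-1)\,r^2dr>0,
\end{equation}
or if, for some $r_*\ge1$,
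\begin{equation}\label{PosSid}
\int_{r_*}^\infty(r-r_*)\bigl(2r(\rho_0-1)+(r+r_*)\rho_0u_0\bigr)dr>0.
\end{equation}
\end{cor}

\section{Preliminaries}\label{Prelim}
We put $a=\rho-1$, $m=\rho u$, $\one=(1,1)$ and
$$
U=(U_1,U_2)=\left(\frac{m-a}2,\frac{m+a}2\right),\qquad
\Pi(U)=\frac{m^2}\rho+p(\rho)-p(1)-a.
$$
The Euler equations for plane waves then read
\begin{equation}\label{Plane}
\pa_tU+\pa_r\bigl((-U_1,U_2)+\tfrac12\Pi(U)\one\bigr)=0.
\end{equation}
Near $U=0$ this system is strictly hyperbolic and genuinely nonlinear, with speeds $\lambda_i=u+(-1)^i\sqrt{p'(\rho)}$. Taylor's formula gives
\begin{equation}\label{Taylor}
\begin{aligned}
\Pi&=\kappa U_2^2+O(|U_1||U|+|U|^3),&\quad
\lambda_2&=1+\kappa U_2+O(|U_1|+|U|^2),\\
\eta&=U_1^2+U_2^2+O(|U|^3),& q&=U_2^2-U_1^2+O(|U|^3).
\end{aligned}
\end{equation}

The \emph{strength} of an $i$-wave is the increment of $U_i$ across it, from left to right. An $i$-wave and an $i'$-wave to its right are \emph{approaching} if $i>i'$, or if $i=i'$ and at least one of the two strengths is negative. The following facts are due to Lax~\cite{Lax} and Glimm~\cite{Gli}; see also \cite[Chapters 9 and 13]{Daf}.

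\begin{lem}\label{Riemann}
There is a neighborhood $\cO$ of $U=0$ with the following properties.

\noindent{\rm (i)} For $U',U''\in\cO$, the Riemann problem for \eqref{Plane} is solved by a $1$-wave followed by a $2$-wave, and the solution satisfies $\pa_t\eta+\pa_rq\le0$. An $i$-wave of negative strength is a shock. An $i$-wave of positive strength is a centered rarefaction, in which $U_i$ increases with the speed $\lambda_i(U)$. All speeds in the $i$-wave are $(-1)^i+O(|U'|+|U''|)$.

\noindent{\rm (ii)} The wave curves and the pair of strengths $\Gamma(U',U'')$ are of class $C^2$, and
$$
\Gamma(U',U'')=\Xi(U',U'')(U''-U')
$$
with a $C^1$ matrix $\Xi$ such that $\Xi(0,0)=I$.

\noindent{\rm (iii)} For $U',U'',U'''\in\cO$ we have
$$
|\Gamma(U',U''')-\Gamma(U',U'')-\Gamma(U'',U''')|\le CD.
$$
Here $D$ is the sum of $|g||g'|$ over the approaching pairs formed by a wave of strength $g$ from $(U',U'')$ and a wave of strength $g'$ from $(U'',U''')$.
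\end{lem}

At the wall, we join a state with $m=0$ and $a=y$ to a given state $U$ by a $2$-wave of strength $g$. To first order this means $U=(-y/2,\,y/2+g)$. By the inverse function theorem, after shrinking $\cO$, the problem has a $C^2$ solution
\begin{equation}\label{Wall}
(y,g)=\cB(U)=(-2U_1,\,U_1+U_2)+O(|U|^2).
\end{equation}

Next we introduce the weights. Fix a smooth nondecreasing function $f$ with $f(s)=1$ for $s\le0$ and $f(s)=s$ for $s\ge2$. For $t\ge0$ and $r\ge1$, set
\begin{gather*}
F=f(t-r-\log r),\qquad w=(t+r)^{3/4},\qquad \omega_0=6(t+2)^{3/4},\\
\omega_1=30(t+r+\log r)^{3/4}(2-r^{-1}),\qquad
\omega_2=F^{3/4}(1+r^{-1/4}).
\end{gather*}

\begin{lem}\label{Weights}
Let $i=1,2$. Then $\omega_i\ge1$, $\omega_1\ge w$, and
\begin{equation}\label{W1}
cwr^{-3/4}\le\omega_i\le Cw.
\end{equation}
If $|\lambda-(-1)^i|\le1/(2r)$, then
\begin{equation}\label{W2}
(\pa_t+\lambda\pa_r)\omega_i\le-cwr^{-2}.
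\end{equation}
For $t\le T$, the second derivatives of $\omega_i$ are bounded by $C_Twr^{-2}$. Finally,
\begin{equation}\label{W3}
\omega_2(t,1)\le2(t+2)^{3/4},\quad
\omega_1(t,1)\ge15(t+2)^{3/4},\quad
\omega_0'(t)\le3(t+2)^{3/4}.
\end{equation}
\end{lem}

\begin{proof}
For $r\le t/4$ we have $t-r-\log r\ge t/2$. Hence $t+r\le CrF$ everywhere, which gives \eqref{W1}.

For $i=1$, the condition on $\lambda$ implies $(\pa_t+\lambda\pa_r)(t+r+\log r)\le0$. For $i=2$ it implies $(\pa_t+\lambda\pa_r)(t-r-\log r)\le0$. Differentiating the last factor of $\omega_i$, we obtain the upper bounds $-cwr^{-2}$ and $-cF^{3/4}r^{-5/4}$, respectively. This proves \eqref{W2}.

The other assertions follow by direct computation, since $F=1$ for $r\ge t$.
\end{proof}

\section{Reduction to a system without linear coupling}\label{Reduction}
The geometric terms in \eqref{Euler} couple $U_1$ and $U_2$ linearly, with the coefficient $1/r$. We remove this coupling by means of a potential $\phi$ of the momentum, as in the classical reduction of spherical sound waves to plane waves. The new unknowns are
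$$
V=(Z,P)=rU+\tfrac12\phi\,\one,\qquad b(t)=\phi(t,1),
$$
where $Z$ is the incoming component and $P$ is the outgoing one. Their initial values are computed from \eqref{Data} with $\phi(0,r)=-\int_r^\infty\rho_0u_0\,ds$.

Conversely, given $V$ and $b$, we define
\begin{equation}\label{Defs}
\begin{gathered}
\phi=\frac1r\Bigl(b+\int_1^r(P+Z)\,ds\Bigr),\qquad
U=\frac1r\Bigl(V-\frac12\phi\,\one\Bigr),\\
K=\int_r^\infty\frac{2m^2}{s\rho}\,ds,\qquad
J=\frac r2\bigl(\Pi(U)-K\bigr),\qquad
H=(-Z,P)+J\,\one.
\end{gathered}
\end{equation}
It follows that
\begin{equation}\label{Ident}
ra=P-Z,\qquad rm=P+Z-\phi,\qquad \pa_r\phi=m.
\end{equation}

\begin{lem}\label{Equiv}
Let $V$ and $b$ be uniformly small. Assume that $V$ has locally bounded variation and that $b$ is Lipschitz. Suppose that
\begin{equation}\label{VEq}
\pa_tV+\pa_rH=0,
\end{equation}
and that the trace of $H=(H_1,H_2)$ at $r=1$ satisfies
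\begin{equation}\label{VBC}
H_2-H_1=b,\qquad H_1+H_2=-b'.
\end{equation}
Then $(\rho,u)$ solves \eqref{Euler}, and $u(t,1)=0$.
\end{lem}

\begin{proof}
By \eqref{Ident}, the difference of the two components of \eqref{VEq} is
$$
r\pa_ta+r\pa_rm+2m=0,
$$
which is the first equation of \eqref{Euler}. We integrate the sum of the components from $1$ to $r$ and use \eqref{VBC}. This gives $\pa_t\phi=-a-\Pi+K$, whose derivative in $r$ is the second equation of \eqref{Euler}. Finally, $m=P+Z-b=0$ at $r=1$.
\end{proof}

Near $r=t$, both $Z$ and $\phi$ will turn out to be negligible, so that $J\approx\kappa P^2/(2t)$. In the variables $\tau=\log t$ and $\sigma=r-t$, the equation for $P$ is then approximately $\pa_\tau P+\kappa P\pa_\sigma P=0$.

\section{A key lemma for the profile equation}\label{KeySec}
The next lemma takes the place of \cite[Lemma 5.1]{KMS}. It is a perturbed form of the convergence to $N$-waves for scalar conservation laws \cite{Lax}, stated for a primitive of the profile.

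\begin{lem}\label{Key}
Let $\mu>0$ and $\tau_0\ge1$. Let $W$ be Lipschitz on $[\tau_0,\infty)\times\R$, with $W_\sigma(\tau,\cdot)$ of bounded variation for each $\tau$. Assume that $|W_\sigma|\le C_0$ and
\begin{align}
&\bigl|W_\tau+\tfrac\kappa2W_\sigma^2\bigr|\le C_0e^{-\mu\tau}&&\text{a.e.},\label{H1}\\
&W_\sigma(\tau,\sigma'')-W_\sigma(\tau,\sigma')\le C_0\Bigl(\frac{\sigma''-\sigma'}\tau+e^{-\mu\tau}\Bigr)&&\text{for }\sigma'<\sigma'',\label{H2}\\
&|W|+|W_\sigma|\le C_0|\sigma|^{-3/4}&&\text{for }|\sigma|\ge\tau^{4/3}.\label{H3}
\end{align}
Then there is $M\ge0$ such that
\begin{align}
\inf_\sigma W(\tau,\sigma)&=-M+O(e^{-\mu\tau}),\label{K1}\\
W_\sigma&=N_M+O(\tau^{-7/12})\quad\text{if }\ \bigl||\sigma|-\sqrt{2\kappa M\tau}\bigr|\ge\tau^{5/12},\label{K2}\\
\sup_\sigma|W_\sigma|&=\sqrt{2M/(\kappa\tau)}+O(\tau^{-7/12}),\label{K3}\\
\int_\R W_\sigma^2\,d\sigma&=\tfrac23(2M)^{3/2}(\kappa\tau)^{-1/2}+O(\tau^{-7/12}).\label{K4}
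\end{align}
The implied constants depend only on $C_0$, $\mu$, $\kappa$ and $\tau_0$.
\end{lem}

\begin{proof}
Averaging \eqref{H2}, we get for every $d>0$
\begin{equation}\label{Quot}
\begin{aligned}
W_\sigma(\tau,\sigma)&\le\frac{W(\tau,\sigma)-W(\tau,\sigma-d)}d+C_0\Bigl(\frac d\tau+e^{-\mu\tau}\Bigr),\\
W_\sigma(\tau,\sigma)&\ge\frac{W(\tau,\sigma+d)-W(\tau,\sigma)}d-C_0\Bigl(\frac d\tau+e^{-\mu\tau}\Bigr).
\end{aligned}
\end{equation}

We first show that \eqref{H1} holds in the viscosity sense, with a larger constant. The upper bound follows by mollification, since the Hamiltonian is convex.

For the lower bound, suppose that $\zeta$ is smooth and that $W-\zeta$ has a local minimum at an interior point $(\tau_1,\sigma_1)$. At this point, for small $d$, the backward difference quotient of $W$ is at most that of $\zeta$, and the forward one is at least that of $\zeta$. In \eqref{Quot} we let $(\tau,\sigma)\to(\tau_1,\sigma_1)$ and then $d\to0$. This yields
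$$
\limsup_{(\tau,\sigma)\to(\tau_1,\sigma_1)}|W_\sigma(\tau,\sigma)-\zeta_\sigma(\tau_1,\sigma_1)|\le C_0e^{-\mu\tau_1}.
$$
Hence $W_\tau\ge-\frac\kappa2\zeta_\sigma(\tau_1,\sigma_1)^2-Ce^{-\mu\tau_1}$ almost everywhere near $(\tau_1,\sigma_1)$. For small $d>0$ we deduce
\begin{align*}
\zeta(\tau_1,\sigma_1)-\zeta(\tau_1-d,\sigma_1)
&\ge W(\tau_1,\sigma_1)-W(\tau_1-d,\sigma_1)\\
&\ge-d\left(\tfrac\kappa2\zeta_\sigma(\tau_1,\sigma_1)^2+Ce^{-\mu\tau_1}\right).
\end{align*}
Dividing by $d$ and letting $d\to0$ gives the required inequality.

For $\tau>s\ge\tau_0$, consider the Hopf--Lax solution
$$
W^s(\tau,\sigma)=\min_{x\in\R}\Bigl\{W(s,x)+\frac{(\sigma-x)^2}{2\kappa(\tau-s)}\Bigr\}.
$$
We use the comparison principle \cite{CEL}: a bounded, uniformly continuous viscosity subsolution of $W_\tau+\frac\kappa2W_\sigma^2=0$ stays below such a supersolution if it does so initially. Applied to $W^s$ and $W\pm C\int_s^\tau e^{-\mu\tau'}d\tau'$ on finite time intervals, it gives
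\begin{equation}\label{Comp}
|W-W^s|\le Ce^{-\mu s}\qquad\text{for }\tau>s.
\end{equation}
In particular, $W$ is bounded. Since $\inf W^s(\tau,\cdot)=\inf W(s,\cdot)\le0$, we also obtain \eqref{K1} for some $M\ge0$.

From now on we may assume that $\tau$ is large. We take $s=\tau^{1/8}$. Choose a constant $C_1\ge1+\sqrt{2\kappa M}$ such that every minimizer $x$ in the definition of $W^s$ satisfies $|\sigma-x|\le C_1\sqrt\tau$.

If $|\sigma|\ge2C_1\sqrt\tau$, then $|x|\ge|\sigma|/2$, and \eqref{H3} at time $s$ shows that $|W^s(\tau,\sigma)|\le C|\sigma|^{-3/4}$. We use \eqref{Comp} for $|\sigma|\le\tau^{4/3}$, and \eqref{H3} at time $\tau$ otherwise, to get
\begin{equation}\label{Far}
|W(\tau,\sigma)|\le C|\sigma|^{-3/4},\qquad|\sigma|\ge2C_1\sqrt\tau.
\end{equation}

Let $|\sigma|\le2C_1\sqrt\tau$. For $|x|\ge\tau^{1/4}$ we have $|W(s,x)|\le C\tau^{-3/16}$, so the minimum over these $x$ in the definition of $W^s$ is $O(\tau^{-3/16})$. The same bound and \eqref{K1} give
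$$
\min_{|x|\le\tau^{1/4}}W(s,x)=-M+O(\tau^{-3/16}).
$$
For $|x|\le\tau^{1/4}$, the quadratic term equals $\sigma^2/(2\kappa\tau)+O(\tau^{-1/4})$. Together with \eqref{Comp} and \eqref{Far}, these facts show that
$$
W(\tau,\sigma)=\min\Bigl\{0,\frac{\sigma^2}{2\kappa\tau}-M\Bigr\}+O(\tau^{-1/6})
$$
uniformly in $\sigma\in\R$. The main term is a primitive of $N_M$. Thus \eqref{Quot} with $d=\tau^{5/12}$ gives
$$
\frac1d\int_\sigma^{\sigma+d}N_M\,d\sigma'-C\tau^{-7/12}\le W_\sigma(\tau,\sigma)
\le\frac1d\int_{\sigma-d}^\sigma N_M\,d\sigma'+C\tau^{-7/12},
$$
and \eqref{K2} and \eqref{K3} follow.

These two estimates imply
$$
\int_{|\sigma|\le3C_1\sqrt\tau}W_\sigma^2\,d\sigma=\int_\R N_M^2\,d\sigma+O(\tau^{-7/12}).
$$
For $3C_1\sqrt\tau\le|\sigma|\le\tau^{4/3}$ we use \eqref{Far} and \eqref{Quot} with $d=\tau^{1/2}|\sigma|^{-3/8}$, which give $|W_\sigma|\le C\tau^{-1/2}|\sigma|^{-3/8}$. For $|\sigma|\ge\tau^{4/3}$ we use \eqref{H3}. Each of these two regions contributes $O(\tau^{-2/3})$ to the integral of $W_\sigma^2$. Computing $\int N_M^2\,d\sigma$, we obtain \eqref{K4}.
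\end{proof}

\section{Proof of Theorem~\ref{Main}}\label{ProofSec}
\subsection{The approximate solutions}
We apply Glimm's random choice method to \eqref{VEq}--\eqref{VBC}, with a fractional step as in Dafermos--Hsiao~\cite{DH}. Let $0<h\le1$, and put
$$
\dt=h/4,\qquad t_n=n\dt,\qquad r_j=1+jh.
$$
Let $\theta_0,\theta_1,\dots$ be independent and uniformly distributed in $(0,1)$. We denote by $\E_n$ the expectation with respect to $\theta_n$.

At step $n$ we are given a number $b^n$ and a function $V^n$, which equals a constant $V_j^n$ on the cell $(r_j,r_{j+1})$ for each $j\ge0$ and tends to zero at infinity. For $n=0$ we take $b^0=\phi(0,1)$ and the cell averages of $V(0,\cdot)$. We define $\phi^n$, $U^n$, $K^n$, $J^n$ and $H^n$ by \eqref{Defs}. The step is called \emph{admissible} if $U^n$ takes its values in $\cO$. The affine map
$$
V\longmapsto U=\bigl(V-\tfrac12\phi^n(r_j)\one\bigr)/r_j
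$$
will be called the \emph{frame} at the node $j$.

At each node $j\ge1$ we solve the Riemann problem for \eqref{Plane} with the states $U^n(r_j\mp0)$. At the node $0$ we solve the wall problem \eqref{Wall}. We express these solutions in terms of $V$ through the frames, and multiply the strengths at the node $j$ by $r_j$. The strengths $\gamma_j^n=(\gamma^n_{j,1},\gamma^n_{j,2})$ are therefore
\begin{equation}\label{Strength}
\begin{gathered}
\gamma_j^n=\Xi\bigl(U^n(r_j-0),U^n(r_j+0)\bigr)(V_j^n-V_{j-1}^n),\qquad j\ge1,\\
\gamma_{0,1}^n=0,\qquad(y^n,\gamma_{0,2}^n)=\cB\bigl(V_0^n-\tfrac12b^n\one\bigr).
\end{gathered}
\end{equation}
Let $\hat V_j=(\hat Z_j,\hat P_j)$ be the left state of the $2$-wave at the node $j$. Let $\hat H_j$ be the value of $H$ computed from $\hat V_j$, $r_j$, $\phi^n(r_j)$ and $K^n(r_j)$.

Let $V_j^*$ be the value at $(t_{n+1},r_j+\theta_nh)$ of the solution issuing from the node $j$ if $\theta_n<1/2$, and from the node $j+1$ otherwise. We define
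\begin{equation}\label{Scheme}
\begin{gathered}
V_j^{n+1}=V_j^*+\dt\,S_j\one,\qquad
S_j=-\frac{J^n(r_{j+1}-0)-J^n(r_j+0)}h,\\
b^{n+1}=b^n-\dt\,(\hat H_{0,1}+\hat H_{0,2}).
\end{gathered}
\end{equation}

The sampling acts on the waves as follows. The part of a $2$-wave with speed greater than $4\theta_n$ moves one node to the right. The part of a $1$-wave with speed less than $4(\theta_n-1)$ moves one node to the left. The other parts stay where they are. We call all these parts \emph{pieces}. Only rarefactions can be split, and the pieces keep their order.

Let $\gamma_{j,i}^*$ be the sum of the strengths of the $i$-pieces which end at the node $j$, and put
$$
e_j^n=|\gamma_j^{n+1}-\gamma_j^*|,\qquad e^n=\sum_{j\ge1}e_j^n.
$$
To the $i$-wave at the node $j$ we assign the weight $\omega_i(t_n,r_j)$. Our versions of Glimm's functionals are
$$
L^n=\omega_0(t_n)|y^n|+\sum_{j,i}\omega_i(t_n,r_j)|\gamma_{j,i}^n|,\qquad
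Q^n=\sum(\omega+\omega')|g||g'|.
$$
The last sum runs over all approaching pairs of waves at distinct nodes, with strengths $g,g'$ and weights $\omega,\omega'$. As is usual for boundary problems (see Amadori~\cite{Ama}), incoming waves carry the larger weight. The term containing $y^n$ accounts for the waves which the wall will emit later.

\begin{prp}\label{Apriori}
There are constants $\Lambda\ge1$, $\delta_0>0$ and $C$, depending only on $p$, and for each $T>0$ a number $h_0(T)>0$, with the following property. Let $\delta\le\delta_0$, $h\le h_0(T)$ and $t=t_n\le T$. Suppose that step $n$ is admissible and $L^n\le\delta$. Then
\begin{gather}
\TV(V^n)+\TV(rU^n)\le C\delta,\qquad r|U^n|+|V^n|\le C\delta F^{-3/4},\label{A1}\\
|Z^n|\le C\delta(t+r)^{-3/4},\qquad
|\phi^n|\le C\delta\Bigl((1+t)^{-3/4}+\frac{(r-t)_+}r\Bigr),\label{A2}\\
\|V^{n+1}-V^n\|_{L^1}+|b^{n+1}-b^n|\le C\delta h.\label{A3}
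\end{gather}
The pointwise bounds also hold, with $r=r_j$, for all states in the solution at the node $j$. Moreover, step $n+1$ is admissible, and
\begin{equation}\label{Super}
\E_n\bigl(L^{n+1}+\Lambda Q^{n+1}+e^n\bigr)\le L^n+\Lambda Q^n.
\end{equation}
\end{prp}

\begin{proof}
We omit the index $n$ and write $w_j=w(t,r_j)$. The constants $c$ and $C$ in this proof depend only on $p$. We put
$$
\ell(r)=|y|+\sum_{r_j\le r}|\gamma_j|,\qquad
\cD=w_0|y|+\sum_{j\ge0}w_jr_j^{-2}|\gamma_j|.
$$
By \eqref{W1} we have $\cD\le C\delta$.
\medskip

\noindent{\bf Step 1: Pointwise bounds.}
Let $[\,\cdot\,]_j$ denote the jump at the node $j$, where $\hat V_0$ serves as the left state for $j=0$. Then $|[V]_j|\le C|\gamma_j|$. Since $\hat P_0-\hat Z_0=y$ and $\hat P_0+\hat Z_0=b$, we get from \eqref{Defs} and \eqref{Ident} that
\begin{equation}\label{Sums}
ra=y+\sum_{r_j\le r}[P-Z]_j,\qquad r^2m=\sum_{r_j\le r}r_j[P+Z]_j.
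\end{equation}
This gives the bounds on the variation. Each term of $\ell(r)$ has weight at least $F(t,r)^{3/4}$ in $L$, so we also get
\begin{equation}\label{Uell}
r|U(r)|\le C\ell(r)\le C\delta F^{-3/4}.
\end{equation}

By Lemma~\ref{Riemann}, the oscillation of $Z$ in the solution at the node $j$ is at most $C(|\gamma_{j,1}|+\delta r_j^{-1}|\gamma_{j,2}|)$. Summing from infinity and using Lemma~\ref{Weights}, we obtain the bound for $Z$. The bound for $P=Z+ra$ follows, and so does $|b|=|y+2\hat Z_0|\le C\delta(1+t)^{-3/4}$.

The integral $\int_1^rF^{-3/4}ds$ is at most $Crt^{-3/4}$ for $r\le t/4$, and at most $C(1+t)^{1/4}+(r-t)_+$ in general. This proves the bound for $\phi$.

If $\delta_0$ is small, all speeds $\lambda$ in the $i$-wave at the node $j$ satisfy
\begin{equation}\label{Speeds}
|\lambda-(-1)^i|\le1/(2r_j).
\end{equation}
In particular, no wave travels as far as $h/2$ in one step.
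\medskip

\noindent{\bf Step 2: The source and the change of frame.}
Inside a cell, $ra$ and $r^2m$ are constant by \eqref{Sums}. Therefore $|\pa_rU|\le C|U|/r$ there, and
$$
-\pa_rJ=\tfrac12K+G(U),\qquad
G=\tfrac12\bigl(a\pa_a\Pi+2m\pa_m\Pi-\Pi\bigr)-\frac{m^2}\rho.
$$
The function $G$ is smooth and $G=O(|U|^2)$. The number $S_j$ is the cell average of $\frac12K+G(U)$, and $|\pa_rK|\le C|U|^2/r$. Hence \eqref{Uell} gives
\begin{equation}\label{S1}
|S_j|\le C\delta^2r_j^{-2},\qquad
|S_j-S_{j-1}|\le C\delta\bigl(r_j^{-2}|\gamma_j|+hr_j^{-3}\ell(r_j)\bigr).
\end{equation}
Since $\sum_{j\ge l}hw_jr_j^{-3}\le Cw_lr_l^{-2}$ and $S_j\to0$ as $j\to\infty$, we deduce
\begin{equation}\label{S2}
w_0\bigl(|S_0|+K(1)\bigr)+\sum_{j\ge1}w_j|S_j-S_{j-1}|\le C\delta\cD.
\end{equation}

We have $|V_j^*-V_j|\le C(|\gamma_j|+|\gamma_{j+1}|)$, and \eqref{Scheme} gives
\begin{equation}\label{bStep}
b^{n+1}-b=-\dt\,\bigl(y+O(y^2)-K(1)\bigr).
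\end{equation}
These facts and \eqref{S1} prove \eqref{A3}. It follows that $|\phi^{n+1}-\phi|\le C\delta h/r$ and $|U^{n+1}|\le C\delta/r$, so step $n+1$ is admissible.

Recall also that $|\pa_r\phi|=|m|\le C\delta/r$. Thus each of the following operations changes the value of $U$ attached to a state $V$ near the node $j$ by $O(\delta hr_j^{-2})$: passing to the frame of an adjacent node, passing to the frame of step $n+1$, and adding the source in \eqref{Scheme}.
\medskip

\noindent{\bf Step 3: The new strengths.}
Let $j\ge1$. The pieces ending at the node $j$ join $V_{j-1}^*$ to $V_j^*$, and they come from the node $j$ and one adjacent node. Let $D_j$ be the sum of $|g||g'|$ over the approaching pairs among them.

We write all the states involved in the frame of the node $j$ and apply Lemma~\ref{Riemann}~(iii). Then we add the source and pass to the frame of step $n+1$. By Step 2, the matrices $\Xi$ change by $O(\delta hr_j^{-2})$ in this process. Since our strengths carry the factor $r_j$, we obtain
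$$
e_j\le C\Bigl(r_j^{-1}D_j+\delta hr_j^{-2}\sum_{|l-j|\le1}|\gamma_l|+h|S_j-S_{j-1}|\Bigr).
$$
Put $\cI=\sum_{j\ge1}w_jr_j^{-1}D_j$, and note that $\cI\le C\delta^2$. By \eqref{S2},
\begin{equation}\label{Err}
e^n\le\sum_{j\ge1}w_je_j\le C(\cI+\delta h\cD).
\end{equation}

At the wall, let $g_0=\gamma_{0,1}^*$ be the strength of the arriving $1$-piece. If $\theta_n<1/2$, then $g_0=0$ and $\cB(V_0^*-\frac12b\one)=(y,\gamma_{0,2}^*)$. If $\theta_n\ge1/2$, then $\gamma_{0,2}^*=\gamma_{0,2}$ and $V_0^*-V_0=(g_0,O(\delta|g_0|))$.

By \eqref{S2} and \eqref{bStep}, the rest of the step adds $\frac12\dt\,y\one+O(\delta h\cD/w_0)$ to the argument of $\cB$. Hence \eqref{Wall} gives
\begin{equation}\label{WallStep}
\begin{aligned}
y^{n+1}&=(1-\dt)y-2g_0+O(\delta|g_0|+\delta h\cD/w_0),\\
\gamma_{0,2}^{n+1}&=\gamma_{0,2}^*+\dt\,y+g_0+O(\delta|g_0|+\delta h\cD/w_0).
\end{aligned}
\end{equation}

\noindent{\bf The final step.}
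Put $\beta=(t_{n+1}+2)^{3/4}$. We pass from $(L,Q)$ to $(L^{n+1},Q^{n+1})$ in four stages.

First, we evaluate all weights at the time $t_{n+1}$ and at the new nodes of the pieces, keeping the old list of approaching pairs. Call the results $L'$ and $Q'$. A part of a wave with speed $\lambda$ moves by one node with probability $|\lambda|/4$, so its mean displacement is $\lambda\dt$. By Taylor's formula, \eqref{Speeds} and Lemma~\ref{Weights}, the mean change of its weight is at most
$$
(-c\dt+C_Th^2)w_jr_j^{-2}.
$$
For small $h_0(T)$ we conclude that $\E_nQ'\le Q$ and
$$
\E_nL'\le L-ch\sum_{j\ge0}w_jr_j^{-2}|\gamma_j|+3\beta\dt\,|y|.
$$

Second, we delete the pairs of pieces which now lie at the same node. By \eqref{W1}, this lowers $Q'$ by at least $c\cI$. Then we merge the pieces of the same family at each node. Neither functional increases under merging. Indeed, apart from its weight, a pair of the same family contributes $g_-|g'|+g_+g'_-$, and this is subadditive in each variable, as is $|g||g'|$.

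Third, we replace $\gamma_j^*$ by $\gamma_j^{n+1}$ for $j\ge1$. The linear functional is at most $C\delta$ throughout the process, and all weights are at least $1$. So changing a strength of weight $\omega$ by an amount $x$ changes the quadratic functional by at most $C\delta\omega|x|$. By \eqref{Err}, this stage increases $L+\Lambda Q$ by at most
$$
C(1+\Lambda\delta)(\cI+\delta h\cD).
$$

Fourth, we remove the piece $g_0$ and apply \eqref{WallStep}. By \eqref{W3}, at the wall we have $-\omega_1+2\omega_0+\omega_2\le-\beta$ and $-\omega_0+\omega_2\le-4\beta$. The increase of $L+\Lambda Q$ is therefore at most
$$
(-1+C\Lambda\delta)\beta|g_0|+(-4+C\Lambda\delta)\beta\dt\,|y|+C(1+\Lambda\delta)\delta h\cD.
$$

Suppose that $\Lambda\delta$ is sufficiently small. Adding the four contributions and \eqref{Err}, we find
$$
\E_n(L^{n+1}+\Lambda Q^{n+1}+e^n)\le L+\Lambda Q+(C-c\Lambda)\E_n\cI+(C\delta-c)h\cD.
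$$
We obtain \eqref{Super} by choosing first $\Lambda$ large and then $\delta_0$ small.
\end{proof}

\subsection{Passage to the limit}
From now on, constants may also depend on $R$. We may assume $\eps>0$. There is a constant $C_R$ such that $L^0+\Lambda Q^0\le C_R\eps$. We put $\delta=4C_R\eps$ and take $\eps_0$ so small that step $0$ is admissible and $\delta\le\delta_0$.

Consider
$$
X^n=L^n+\Lambda Q^n+\sum_{l<n}e^l,
$$
and stop the scheme as soon as $X^n>\delta$ or $t_n>T$. By Proposition~\ref{Apriori}, the stopped sequence is a nonnegative supermartingale. Markov's inequality at the stopping time shows that
\begin{equation}\label{Good}
X^n\le\delta\quad\text{for all }t_n\le T
\end{equation}
holds with probability at least $3/4$.

We integrate the Riemann solutions over the two halves of a cell. This gives
$$
\E_nV_j^*=V_j^n-\frac{\dt}h\bigl(H^n(r_j+0)-\hat H_j+\hat H_{j+1}-H^n(r_{j+1}-0)\bigr).
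$$
By the definition of $S_j$, it follows that
\begin{equation}\label{Cons}
\E_nV_j^{n+1}=V_j^n-\frac{\dt}h(\hat H_{j+1}-\hat H_j).
\end{equation}
Similarly, let $\eta_j^n=r_j^2\eta(U^n(r_j+0))$, and let $\hat q_j$ be the value of $r_j^2q$ at $\hat V_j$. The source and the changes of frame alter $r^2\eta$ and $r^2q$ by $O(h)$. Hence Lemma~\ref{Riemann}~(i) gives, locally uniformly,
\begin{equation}\label{Ent}
\E_n\eta_j^{n+1}\le\eta_j^n-\frac{\dt}h(\hat q_{j+1}-\hat q_j)+O(h).
\end{equation}

Let $\zeta$ be a test function, and let $Y_j^n$ be $V_j^n$ or $\eta_j^n$. Up to the stopping time, the sampling error
$$
\sum_n\Bigl\{h\sum_j\zeta(t_n,r_j)\bigl(Y_j^{n+1}-\E_nY_j^{n+1}\bigr)\Bigr\}
$$
is a sum of $O(1/h)$ orthogonal random variables. Each of them is $O(h)$ by \eqref{A3}. So this error tends to zero in probability as $h\to0$. The same is true of
$$
\dt\sum_n\psi(t_n,\theta_n)-\iint\psi\,dt\,d\theta,\qquad\psi\in C_c([0,\infty)\times[0,1]).
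$$
We fix countable dense families of functions $\zeta$ and $\psi$. We can then choose $T\to\infty$, $h\to0$, and one realization of $(\theta_n)$ for each $h$, so that \eqref{Good} holds and all these errors tend to zero. From here on the argument is deterministic.

Let $V^h(t)=V^n$ and $b^h(t)=b^n$ for $t_n\le t<t_{n+1}$. By \eqref{A1}, \eqref{A3} and Helly's theorem, along a subsequence $V^h(t)\to V(t)$ in $L^1_{\rm loc}$ and $b^h(t)\to b(t)$ for every $t$. The limit satisfies \eqref{A1} and \eqref{A2}, takes the initial data, and is Lipschitz in $t$ with values in $L^1_{\rm loc}\times\R$. The quantities in \eqref{Defs} converge by dominated convergence.

On the $j$-th cell we have $\hat H_j=H^n+O(|\gamma_j^n|+h)$. Summation by parts in \eqref{Cons} therefore gives \eqref{VEq}. If we use test functions which do not vanish at $r=1$, it also shows that the trace of $H$ is the weak limit of $\hat H_0$. Now \eqref{VBC} follows from $\hat H_{0,2}-\hat H_{0,1}=b^n$ and \eqref{Scheme}. By Lemma~\ref{Equiv}, we have a weak solution of \eqref{Euler}--\eqref{Data}. It satisfies \eqref{MainTV} and \eqref{MainTail}.

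By \eqref{Ent}, the measure $\pa_t(r^2\eta)+\pa_r(r^2q)$ is locally bounded above by a multiple of the Lebesgue measure. Off the jump set, the derivatives of a function of bounded variation obey the usual chain rule \cite{Vol}, so this measure vanishes there. The jump set has Lebesgue measure zero, and \eqref{EnIneq} follows. In particular, $E(t)\le E(0)$ once the solution is known to have bounded support, which we check next.

For small $\eps_0$, \eqref{Taylor} and \eqref{A1} give $|q|\le(1+1/r)\eta$. We integrate \eqref{EnIneq} over the regions between the curve $r=t+R+\log(1+t)$ and lines of speed $-2$ to its right. This shows that $U=0$ to the right of the curve. There $\phi=2Z$ is independent of $r$, so $\phi$ and $V$ vanish by \eqref{A2}. Consequently,
\begin{equation}\label{Small}
|Z|+|\phi|+|rU_1|+|rU_2-P|\le C\eps(1+t)^{-3/4}.
\end{equation}

\subsection{A one-sided estimate}
We now prove an inequality of Oleinik type, in the spirit of the spreading of rarefaction waves in \cite{GL}. Below, $T_0$ is a large constant depending only on $p$ and $R$.

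\begin{lem}\label{Oleinik}
For $t\ge T_0$ and $1\le r'<r''$ we have
$$
P(t,r'')-P(t,r')\le\frac{2(r''-r')}{\kappa\log t}+Ct^{-1/6}.
$$
\end{lem}

\begin{proof}
We have $|P|\le Ct^{-3/16}$ for $r\le t-t^{1/4}$, and $P=0$ for $r\ge t+t^{1/4}-1$. So it suffices to treat $r',r''\in[t-t^{1/4},t+t^{1/4}]$. After passing to a subsequence and discarding a null set of radii, we may assume that
$$
P^h(t,r')\to P':=P(t,r'),\qquad P^h(t,r'')\to P'':=P(t,r'').
$$
We may also assume $P''-P'\ge t^{-1/4}$.

Going backward from the time $t$ to the time $t^{1/2}$, we construct cell indices $i_n<j_n$ and levels $\alpha_n<\beta_n$ such that
\begin{equation}\label{Levels}
P_{i_n}^n\le\alpha_n,\qquad P_{j_n}^n\ge\beta_n.
\end{equation}
We start from the cells containing $r'$ and $r''$, with the values of $P^h$ there as levels. We continue as long as both cells lie in the strip $|r-t_n|\le2t^{1/4}$.

Let $j=j_{n+1}$ and $\beta=\beta_{n+1}-\dt|S_j|$, so that $P_j^*\ge\beta$. There are three cases.
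\begin{itemize}
\item If $\theta_n\ge1/2$, put $j_n=j$. Let $g_n$ be the strength of the $1$-piece which moves from the node $j+1$ to the node $j$.
\item If $\theta_n<1/2$ and $\hat P_j\ge\beta$, put $j_n=j-1$ and $g_n=\gamma_{j,1}^n$.
\item If $\theta_n<1/2$ and $\hat P_j<\beta$, put $j_n=j$ and $g_n=0$.
\end{itemize}
In the third case $\hat P_j<\beta\le P_j^*$, so the $2$-wave at the node $j$ is a rarefaction. Hence $P_j^n\ge\beta$, and $4\theta_n$ is at least the speed of the state with $P=\beta$ in this wave.

Across a $1$-piece of strength $g_n$, the value of $P$ changes by at most $C|g_n|/r_j$. Thus $\beta_n=\beta-C|g_n|/r_j$ satisfies \eqref{Levels} in all three cases.

Similarly, let $i=i_{n+1}$ and $\alpha=\alpha_{n+1}+\dt|S_i|$, so that $P_i^*\le\alpha$.
\begin{itemize}
\item If $\theta_n\ge1/2$, put $i_n=i$. Let $g_n'$ be the strength of the $1$-piece which moves from the node $i+1$ to the node $i$.
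\item If $\theta_n<1/2$ and $P_i^n\le\alpha$, put $i_n=i$ and $g_n'=0$.
\item If $\theta_n<1/2$ and $P_i^n>\alpha$, put $i_n=i-1$ and $g_n'=\gamma_{i,1}^n$.
\end{itemize}
In the third case the $2$-wave at the node $i$ is a rarefaction. Hence $\hat P_i\le\alpha$, and $4\theta_n$ is at most the speed of the state with $P=\alpha$ in this wave. We put $\alpha_n=\alpha+C|g_n'|/r_i$.

By construction,
$$
\sum_{l>j_{n+1}}|\gamma_{l,1}^{n+1}|\le\sum_{l>j_n}|\gamma_{l,1}^n|-|g_n|+e^n.
$$
Therefore $\sum_n|g_n|\le C\delta$ by \eqref{Good}, and likewise $\sum_n|g_n'|\le C\delta$. In view of \eqref{S1}, each level changes by at most $Ct^{-1/2}$ in total. So $\alpha_n<\beta_n$ persists. Since $i_{n+1}<j_{n+1}$ implies $i_n\le j_n$, it follows from \eqref{Levels} that $i_n<j_n$.

In the strip, at a time $s\in[t^{1/2},t]$, we have $|r-s|\le2s^{1/2}$. Thus \eqref{Taylor}, \eqref{A1} and \eqref{A2} give
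$$
\lambda_2=1+\kappa P/s+O(s^{-3/2})
$$
for all states in the Riemann solutions there. Define
$$
\lambda'(s)=1+\frac{\kappa P'+C_2t^{-1/4}}s,\qquad
\lambda''(s)=1+\frac{\kappa P''-C_2t^{-1/4}}s
$$
with a large constant $C_2$. For small $h$, we have shown that $j_n=j_{n+1}-1$ whenever $4\theta_n<\lambda''(t_n)$, and that $i_n=i_{n+1}-1$ only if $4\theta_n\le\lambda'(t_n)$.

By our choice of the realizations, the points $(t_n,\theta_n)$ become equidistributed as $h\to0$. Hence, uniformly in $n$,
$$
r'-\int_{t_n}^t\lambda'\,ds-o(1)\le r_{i_n}<r_{j_n}\le r''-\int_{t_n}^t\lambda''\,ds+o(1).
$$
Both integrals equal $t-t_n+O(\log t)$. So the cells do not leave the strip, and the construction reaches the time $t^{1/2}$. Letting $h\to0$ at that time, we obtain
$$
r''-r'\ge\bigl(\kappa(P''-P')-2C_2t^{-1/4}\bigr)\tfrac12\log t,
$$
which proves the lemma.
\end{proof}

\subsection{The asymptotic behavior}
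\begin{proof}[End of the proof of Theorem~\ref{Main}]
It remains to prove \eqref{MainSup} and \eqref{MainN} for $t\ge T_0$. We define the locally Lipschitz functions
$$
A=-\int_r^\infty P\,ds,\qquad B=-\int_r^\infty Z\,ds.
$$
Then $A+B=r\phi$, and \eqref{VEq} gives
\begin{equation}\label{Rays}
(\pa_t+\pa_r)A=(\pa_t-\pa_r)B=-J\qquad\text{a.e.}
\end{equation}
We will integrate these equations along almost every ray. The resulting bounds extend to all rays by continuity.

In the integral defining $K$, we use \eqref{A1} for $s\le t/4$ and $E(t)\le E(0)$ for $s\ge t/4$. This yields
\begin{equation}\label{JBound}
rK\le\frac C{r(1+t)},\qquad
|J|\le\frac Cr\Bigl(F^{-3/2}+\frac1{1+t}\Bigr).
\end{equation}

For large $t$, the incoming ray which ends at $(t,1)$ meets the support of $J$ only where $r\le t/2+C\log t$. On this ray, the part $r\le t/8$ and the remaining part each contribute $O(t^{-1}\log t)$ to the integral of $|J|$. Hence, by \eqref{Small},
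\begin{equation}\label{AtWall}
|B(t,1)|\le Ct^{-1}\log t,\qquad |A(t,1)|\le Ct^{-3/4}.
\end{equation}

Now let $\Sigma=t-r\ge(\log t)^{4/3}$. On the outgoing ray from $(\Sigma+1,1)$ to $(t,r)$ we have $F\ge c\Sigma$. Therefore
\begin{equation}\label{ATail}
|A(t,r)|\le C\Bigl(\Sigma^{-3/4}+\Sigma^{-3/2}\log t+\int_1^\infty\frac{ds}{s(s+\Sigma)}\Bigr)\le C\Sigma^{-3/4}.
\end{equation}

Choose a smooth function $\chi$ with $\chi(x)=0$ for $x\le1/4$ and $\chi(x)=1$ for $x\ge1/2$. Put
$$
W(\tau,\sigma)=\chi(r/t)A(t,r),\qquad \tau=\log t,\quad\sigma=r-t,
$$
and extend $W$ by zero for $r<1$. We check the hypotheses of Lemma~\ref{Key} with $\mu=1/6$ and $\tau_0=\log T_0$.

Condition \eqref{H3} follows from \eqref{ATail}, \eqref{A1} and the bound on the support.

For $r\le t/2$, the quantities $P$, $W_\sigma$ and $W_\tau$ are all $O(t^{-3/4})$, by \eqref{A1}, \eqref{JBound} and \eqref{ATail}. For $r\ge t/2$ we have $W_\sigma=P$. Thus \eqref{H2} follows from Lemma~\ref{Oleinik}.

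For $r\ge t/2$, we get from \eqref{Taylor}, \eqref{Small} and \eqref{JBound} that
$$
W_\tau=-tJ=-\frac{\kappa t}{2r}P^2+O(t^{-3/4})=-\frac\kappa2W_\sigma^2+O(t^{-3/4}).
$$
In the last step we used $|t-r|P^2\le C\log t$, which follows from \eqref{A1} and the bound on the support. This proves \eqref{H1}.

Finally, \eqref{Small} shows that, for all $r>1$,
\begin{equation}\label{Final}
r(\rho-1)=W_\sigma+O(t^{-3/4}),\qquad ru=W_\sigma+O(t^{-3/4}).
\end{equation}
Hence \eqref{K3} and \eqref{K2} give \eqref{MainSup} and \eqref{MainN}.
\end{proof}

\section{Proof of the corollaries}\label{CorSec}
\begin{proof}[Proof of Corollary~\ref{Energy}]
By \eqref{A1} we have $|U|\le Ct^{-3/4}$, so
$$
\eta=\tfrac12\bigl(1+O(t^{-3/4})\bigr)\bigl((\rho-1)^2+u^2\bigr).
$$
The errors in \eqref{Final} are supported in an interval of length $O(t)$, so their $L^2$ norms are $O(t^{-1/4})$. Thus $E(t)=\int W_\sigma^2\,d\sigma+O(t^{-1/4})$, and \eqref{K4} gives the result.
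\end{proof}

\begin{proof}[Proof of Corollary~\ref{Positive}]
We use a monotone quantity of the kind introduced by Sideris~\cite{Sid}. We claim that $M>0$ if
\begin{equation}\label{Neg}
\int_{r_*}^\infty A(t_*,r)\,dr<0\qquad\text{for some }t_*\ge0,\ r_*\ge1.
\end{equation}
Since $p$ is convex, $\Pi\ge m^2/\rho$. Hence, for every $x\ge1$,
\begin{equation}\label{Sign}
\int_x^\infty rK\,dr=\int_x^\infty\frac{r^2-x^2}r\,\frac{m^2}\rho\,dr\le\int_x^\infty r\Pi\,dr,
\end{equation}
that is, $\int_x^\infty J\,dr\ge0$. By \eqref{Rays}, the function
$$
I(t)=\int_{r_*+t-t_*}^\infty A(t,r)\,dr
$$
is nonincreasing for $t\ge t_*$.

If $M=0$, then \eqref{K1} gives $A\ge-Ct^{-1/6}$ for $r\ge t/2$. The integrand of $I(t)$ is supported in an interval of length $O(\log t)$. Thus $\liminf_{t\to\infty}I(t)\ge0$, which contradicts \eqref{Neg}. This proves the claim.

Integration by parts shows that the integral in \eqref{PosSid} equals $-4\int_{r_*}^\infty A(0,r)\,dr$. So \eqref{PosSid} implies \eqref{Neg}.

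Now assume \eqref{PosMass}. By the conservation of mass and \eqref{Ident},
\begin{equation}\label{Mass}
\int_1^\infty(\rho_0-1)r^2dr=\int_1^\infty r\,\pa_r(A-B)\,dr
=-(A-B)(t,1)-\int_1^\infty(A-B)\,dr.
\end{equation}
The boundary term tends to zero by \eqref{AtWall}. For large $s$, \eqref{Sign} and \eqref{A1} give
$$
\int_1^\infty|J(s,r)|\,dr\le C\int_1^\infty r|U(s,r)|^2dr\le C\Bigl(\frac{\log s}{s^{3/2}}+\frac{E(s)}s\Bigr).
$$
For large $t$, the incoming rays which end at the time $t$ do not meet the support of the solution before the time $t/3$. Therefore \eqref{Rays} and Corollary~\ref{Energy} yield
$$
\int_1^\infty|B(t,r)|\,dr\le\int_{t/3}^t\int_1^\infty|J|\,dr\,ds\longrightarrow0\qquad(t\to\infty).
$$
By \eqref{Mass}, $\int_1^\infty A(t,r)\,dr$ has a negative limit. Hence \eqref{Neg} holds with $r_*=1$ and $t_*$ large.
\end{proof}

\end{document}
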